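\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\FavC}{\Fav_{\cC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\numberwithin{equation}{section}

\title[The sharp decay of the Favard length]{The sharp rate of decay of the Favard length and the Favard curve length for the four-corner Cantor set}
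\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_n$ be the $n$th generation of the four-corner Cantor set.
We prove that the Favard length of $K_n$ is $O(n^{-1}\log n)$.
This matches the lower bound of Bateman and Volberg; the best previous upper bound was $n^{-1/5+\eps}$.
The same upper bound holds for the Favard curve length, for all the curves considered by Cladek, Davey, and Taylor.
We also prove a matching lower bound for those curves that have a tangent of slope $\pm2$ or $\pm\frac12$, such as circles and ellipses.
\end{abstract}

\maketitle

\section{Introduction}

In the {\bf Buffon needle problem}, one asks how often a random line meets a compact set $S\subset[0,1]^2$.
Up to a constant factor, the answer is the {\bf Favard length}
$$\Fav(S)=\int_{\mathbb S^1}|\proj_\omega(S)|\,d\omega,$$
where $\proj_\omega$ is orthogonal projection onto the direction $\omega$ and $|\cdot|$ is Lebesgue measure.
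In the {\bf Buffon curve problem}, the line is replaced by a random translate of a fixed curve.

\begin{defn}[Favard curve length]
For a curve $\cC\subset\R^2$ and a compact set $S\subset\R^2$, let
$$\FavC(S)=\bigl|\{z\in\R^2:(z+\cC)\cap S\ne\emptyset\}\bigr|=|S-\cC|.$$
We call $\cC$ {\em admissible} if it is a finite union of compact $C^1$ arcs, on each of which the unit tangent vector is a bi-Lipschitz function of arclength.
\end{defn}

The standard test case for both problems is the four-corner Cantor set, whose $n$th generation is
$$K_n=C_n\times C_n,\qquad C_n=\Bigl\{\sum_{k=1}^n c_k4^{-k}:c_k\in\{0,3\}\Bigr\}+[0,4^{-n}].$$
We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$.
Constants are absolute, except that they may depend on the curve when one is present.

Besicovitch's projection theorem gives $\Fav(K_n)\to0$, with no rate.
Mattila \cite{Mat90} showed that $\Fav(K_n)\gtrsim n^{-1}$, and Peres and Solomyak \cite{PS02} found the first explicit upper bound.
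Nazarov, Peres, and Volberg \cite{NPV} proved the power law $n^{-1/6+\eps}$.
To our knowledge, the strongest estimates until now were the following two, from \cite{Mar} and \cite{BaV}.

\begin{thm}[Marshall]\label{MarThm}
For each $\eps>0$ there is $C_\eps$ such that $\Fav(K_n)\le C_\eps n^{-1/5+\eps}$ for all $n\ge1$.
\end{thm}

\begin{thm}[Bateman, Volberg]\label{BVThm}
For all $n\ge2$, we have $\Fav(K_n)\gtrsim n^{-1}\log n$.
\end{thm}

Faster decay is known for other sets.
Sharp rates for random Cantor sets are found in \cite{PS02, CSS}, and \cite{JMMR} constructs self-similar sets with rotations whose exponents approach $1$.

For admissible curves, Cladek, Davey, and Taylor \cite{CDT} proved that
$$n^{-1}\lesssim\FavC(K_n)\le C_\eps n^{-1/6+\eps},$$
and raised the question of gaining a factor of $\log n$ on the left.
Bongers and Taylor \cite{BT} extended the lower bound to general transversal families of maps.
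{\L}aba, McDonald, and Taylor \cite{LMT} extended the comparison with linear projections that lies behind the upper bound.
Through this comparison, Theorem \ref{MarThm} gives the exponent $1/5$ for curves as well.
Circles whose radius grows with $n$ were treated by Bond and Volberg \cite{BoV}.

Our first main result determines the order of the Favard length of $K_n$.

\begin{thm}[Upper bound for Favard length and Favard curve length]\label{upperBd}
For all $n\ge2$ and every admissible curve $\cC$,
$$\Fav(K_n)\lesssim\frac{\log n}{n}\qquad\text{and}\qquad\FavC(K_n)\lesssim\frac{\log n}{n}.$$
In particular, by Theorem \ref{BVThm}, $\Fav(K_n)\simeq n^{-1}\log n$.
\end{thm}

Our second main result shows that the bound for curves is also optimal.

\begin{thm}[Lower bound for Favard curve length]\label{lowerBd}
Suppose that one of the arcs of the admissible curve $\cC$ has a tangent of slope $\pm2$ or $\pm\frac12$.
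Then for all $n\ge2$,
$$\FavC(K_n)\gtrsim\frac{\log n}{n}.$$
\end{thm}

For curves with no such tangent, we do not determine where between $n^{-1}$ and $n^{-1}\log n$ the true rate lies.

Several ingredients of the proofs come from earlier work.
From \cite{NPV} we take the plan of following the $L^2$ norm of a projection through the scales, the use of self-similarity to propagate high multiplicity, and the use of the product formula for the sine.
Section \ref{SecDecor} linearizes at the square root of the scale, a method of Kaufman \cite{Kau} that is developed in \cite{MS, BY}.
The principle that tiling directions are rational is due to Kenyon \cite{Ken} and Lagarias and Wang \cite{LW}; Sections \ref{SecTiling} and \ref{SecRational} give a quantitative counterpart by a different argument.
The passage from lines to curves is that of \cite{CDT}, and the proof of Theorem \ref{lowerBd} adapts the pair counting of \cite{BaV}.

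Section \ref{Curves} reduces Theorem \ref{upperBd} to an estimate for linear projections and gives examples.
That estimate is proved in Section \ref{UBS}, and Theorem \ref{lowerBd} is proved in Section \ref{LBS}.

\section{The curves}\label{Curves}

\subsection{Simplifications}

Set
$$\pi_t(x,y)=x+ty,\qquad L_n(t)=\bigl|\pi_t(\tfrac13K_n)\bigr|,\qquad J=[\tfrac12,1].$$

\begin{lem}[Reduction to linear projections]
Theorem \ref{upperBd} follows from the estimate
\begin{equation}\label{goal}
\int_JL_N(t)\,dt\lesssim\frac{\log N}{N}\qquad(N\ge2).
\end{equation}
\end{lem}

\begin{proof}
The symmetries of the square give $\Fav(K_n)\simeq\int_0^1L_n$ and $L_n(t)=tL_n(1/t)$.
So \eqref{goal} also holds with $[\frac12,2]$ in place of $J$.
The set $C_n$ is contained in $C_{n-j}$ and is a union of $2^j$ translates of $4^{-j}C_{n-j}$.
Hence $L_n(4^{-j}t)\le2^{-j}L_{n-j}(t)$, and
$$\int_0^1L_n\lesssim2^{-n}+\sum_{0\le j\le n/2}8^{-j}\int_{1/2}^2L_{n-j}\lesssim\frac{\log n}{n}.$$

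For curves we follow \cite{CDT}.
By subadditivity and symmetry, we may take $\cC$ to be the graph of a function $\varphi$ on a compact interval $I$, with $|\varphi'|\le1$ and $\varphi'$ bi-Lipschitz.
Let $Q$ be a square of $K_n$ with lower left corner $(x_0,y_0)$.
The vertical slice of $(K_{2n}\cap Q)-\cC$ over $\alpha\in\R$ is
$$\{y-\varphi(x-\alpha):(x,y)\in K_{2n}\cap Q,\ x-\alpha\in I\}.$$
The slices with $x_0-\alpha\notin I$ contribute area $O(4^{-2n})$.
Any other slice lies within $O(4^{-2n})$ of a translate of $4^{-n}\{y-\varphi'(x_0-\alpha)x:(x,y)\in K_n\}$.
This set is a union of intervals of length at least $4^{-2n}$, so the slice has measure $\lesssim4^{-n}L_n(|\varphi'(x_0-\alpha)|)$.
Integrating in $\alpha$ and summing over $Q$ gives $\FavC(K_{2n})\lesssim4^{-n}+\int_0^1L_n$.
Odd generations follow by monotonicity.
\end{proof}

\subsection{Examples}

Circles and ellipses are admissible and have tangents of every slope, so $\FavC(K_n)\simeq n^{-1}\log n$ for them.
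For instance, the union of all unit circles centered in $K_n$ has area comparable to $n^{-1}\log n$.
The same rate holds for the parabolic arc $\{(x,x^2):0\le x\le a\}$ when $a\ge\frac14$.

\section{The upper bound}\label{UBS}

In this section we prove \eqref{goal}.
We study the energy of the projected Cantor measure, that is, its squared $L^2$ norm at resolution $4^{-n}$.
There are three steps.
First, the energy gained in one generation converges exponentially fast to a limit $F(t)$.
Second, a steady gain of energy forces the projection to shrink.
Third, $F(t)$ is rarely small: if it is, then the projected squares nearly tile, and $t$ is usually very close to a rational with small denominator.

\subsection{Energies}

We write $e(x)=e^{2\pi ix}$ and $\sinc x=\sin(\pi x)/(\pi x)$, and $\|x\|$ is the distance from $x$ to $\Z$.
Throughout, $t\in J$, and dependence on $t$ is often suppressed.

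Let $\alpha_k,\beta_k$ ($k\ge1$) be independent and uniform in $\{0,1\}$.
Let $\mu$ be the law of $X=\sum_k(\alpha_k,\beta_k)4^{-k}$, and let $\mu_t$ be the law of $\pi_tX$.
Each square of $\frac13K_n$ has $\mu$-measure $4^{-n}$.
With $X'$ an independent copy of $X$, put
$$D=(D_1,D_2)=X-X'=\sum_{k\ge1}d_k4^{-k},\qquad d_k=(\alpha_k-\alpha_k',\beta_k-\beta_k').$$
Then $D_1,D_2$ are independent, $|D_i|\le\frac13$, and
$$\rho(\xi):=\EE\,e(\xi D_i)=\prod_{k\ge1}\cos^2(\pi4^{-k}\xi).$$

Define $\psi(u)=c\int_{1/400}^{1/200}\sinc^4(vu)\,dv$, with $c$ chosen so that $\int\psi=1$, and let $\Lambda=\psi*\psi$.
Then $\psi(u)\simeq\Lambda(u)\simeq(1+|u|)^{-4}$.
The function $\wh\Lambda\ge0$ is even, $C^2$, nonincreasing on $[0,\infty)$, and positive exactly on $(-\frac1{100},\frac1{100})$.
Consequently,
\begin{equation}\label{W}
0\le W(\xi):=\wh\Lambda(\xi/4)-\wh\Lambda(\xi)\lesssim\xi^2\,\one_{\{|\xi|\le1/25\}}.
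\end{equation}
Write $\psi_n(u)=4^n\psi(4^nu)$ and $\Lambda_n(u)=4^n\Lambda(4^nu)$, and define
$$G_n(u)=\EE\,\Lambda_n(u+\pi_tD),\qquad g_n=G_{n+1}-G_n.$$
The {\bf energy} and its {\bf increment} are
$$E_n=G_n(0)=\|\psi_n*\mu_t\|_2^2,\qquad F_n=g_n(0)=E_{n+1}-E_n.$$
The Fourier transforms
$$\wh G_n(\xi)=\wh\Lambda(4^{-n}\xi)\rho(\xi)\rho(t\xi),\qquad \wh g_n(\xi)=W(4^{-n}\xi)\rho(\xi)\rho(t\xi)$$
are nonnegative, so $G_n\le E_n$ and $|g_n|\le F_n$.
Also $1\lesssim E_n\le E_{n+1}\lesssim E_n$.
Since $|\pi_tD|\le\frac23$,
\begin{equation}\label{tails}
G_0\simeq\Lambda,\qquad G_n(u)\lesssim4^{-3n}\Lambda(u)\ \text{ for }|u|\ge1,\qquad G_n\lesssim E_n\Lambda.
\end{equation}

Next we record the effect of self-similarity.
Rescaling gives
\begin{equation}\label{cond}
\EE\bigl[\Lambda_n(\pi_tD);\ d_1=\dots=d_k=0\bigr]=E_{n-k}\qquad(0\le k\le n).
\end{equation}
Let $Z_j$ be the set of points $z=\sum_{i=0}^jv_i4^i$ with digits $v_i\in\{-1,0,1\}^2$ and $v_j\ne0$.
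The digits are determined by $z$, and $\frac234^j\le|z|_\infty\le\frac434^j$.
Let $w(z)=2^{-a}$, where $a$ is the total number of nonzero coordinates of the digits, and let $w(0)=1$.
The integer point $\sum_{i\le k}d_i4^{k-i}$ takes each value $z\in\{0\}\cup Z_0\cup\dots\cup Z_{k-1}$ with probability $4^{-k}w(z)$.
Conditioning on this point yields
\begin{equation}\label{rec}
G_{k+n}(u)=\sum_{z\in\{0\}\cup Z_0\cup\dots\cup Z_{k-1}}w(z)\,G_n(4^ku+\pi_tz).
\end{equation}
Taking differences at $u=0$, we get
\begin{equation}\label{Frec}
F_{j+n}=\sum_{z\in Z_j}w(z)G_n(\pi_tz),\qquad\text{and so}\qquad F_j\simeq\sum_{z\in Z_j}w(z)\Lambda(\pi_tz).
\end{equation}
One more difference gives
\begin{equation}\label{Ddef}
|F_{j+n+1}-F_{j+n}|\le\cD_{j,n}:=\sum_{z\in Z_j}w(z)\,|g_n(\pi_tz)|.
\end{equation}

We now state the three steps.
Let $\theta=(27/32)^{1/4}$.

\begin{prop}[Decorrelation of distinct squares]\label{decor}
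For all $j,n\ge0$, we have $\int_J\cD_{j,n}\,dt\lesssim\theta^n$.
\end{prop}

By \eqref{Ddef} with $j=0$, it follows that $F=\lim F_n$ exists almost everywhere on $J$, and that
\begin{equation}\label{conv}
\int_J\sum_{n\ge m}|F_n-F|\,dt\lesssim\theta^m.
\end{equation}
Hence $B:=\sup_{n\ge0}(E_n-nF)$ is finite almost everywhere.
Note that $B\ge E_0\gtrsim1$.

\begin{prop}[Energy growth gives small projections]\label{prune}
Let $t\in J$ and $m,N\ge1$.
If $F_m>0$ and $\sum_{j<N}\cD_{j,m}\le F_m/4$, then
$$L_N(t)\lesssim\frac{E_m}{NF_m}.$$
\end{prop}

\begin{prop}[Slow growth is rare]\label{weak}
For all $\eps>0$, we have $|\{t\in J:F\le\eps B\}|\lesssim\eps$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{upperBd}]
Let $N$ be large, and choose $m\simeq\log N$ with $\theta^m\le N^{-4}$.
By Proposition \ref{decor} and \eqref{conv}, outside a set of measure $O(1/N)$ we have
$$|F_m-F|+\sum_{j<N}\cD_{j,m}\le N^{-2}.$$
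Suppose that this holds and that $B/F\le N$.
Then $F\gtrsim1/N$, so $F_m\ge F/2$ and Proposition \ref{prune} applies.
Since $E_m\le mF+B$, it gives $L_N\lesssim(m+B/F)/N$.
For all other $t$ we use $L_N\le1$.
By Proposition \ref{weak},
$$\int_JL_N\,dt\lesssim\frac mN+\frac1N\int_J\min\Bigl(N,\frac BF\Bigr)dt\lesssim\frac{\log N}{N},$$
which is \eqref{goal}.
\end{proof}

\subsection{Decorrelation}\label{SecDecor}

\begin{proof}[Proof of Proposition \ref{decor}]
For $z=(z_1,z_2)\in Z_j$ we have $\int_J\Lambda(\pi_tz)\,dt\lesssim4^{-j}$.
This is a change of variables if $|z_2|\ge|z_1|/2$, and otherwise $|\pi_tz|\gtrsim4^j$ on $J$.
Since $\sum_{Z_j}w=3\cdot4^j$,
\begin{equation}\label{mean}
\int_J\sum_{z\in Z_j}w(z)\Lambda(\pi_tz)\,dt\lesssim1.
\end{equation}
This settles the cases $n\le1$.
The functions $g_n$ also satisfy \eqref{rec}, so $\cD_{j,k+n}\le\cD_{j+k,n}$.
We may therefore move half of the second index into the first, and it suffices to prove
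\begin{equation}\label{half}
\int_J\cD_{j,n}\,dt\lesssim(27/32)^{n/2}\qquad\text{for }j\ge n\ge1.
\end{equation}

By \eqref{tails} and \eqref{mean}, the terms with $|\pi_tz|\ge1$ contribute $O(4^{-3n})$.
Divide $J$ into $4^n$ equal intervals $I$.
Let $Z(I)$ be the set of $z\in Z_j$ with $|\pi_tz|\le1$ for some $t\in I$, and put
$$p_I=4^{-j-1}\sum_{z\in Z(I)}w(z),\qquad g_I^*(u)=\sup_{t\in I}|g_n(u)|.$$
Each $z\in Z(I)$ has $|z_2|\ge|z|_\infty-1\gtrsim4^j$.
Substituting $u=\pi_tz$ and applying Cauchy--Schwarz on $|u|\le1$, we see that the remaining terms contribute
\begin{equation}\label{CS}
\lesssim\sum_Ip_I\|g_I^*\|_2\le\Bigl(\sum_Ip_I^2\Bigr)^{1/2}\Bigl(\sum_I\|g_I^*\|_2^2\Bigr)^{1/2}.
\end{equation}

Let $D_1'$ be an independent copy of $D_1$.
The first $n$ digits of $D_1$ and $D_1'$ agree with probability $(3/8)^n$, and different strings of digits give different multiples of $4^{-n}$.
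By Cauchy--Schwarz, for any fixed $C$,
\begin{equation}\label{collide}
\PP(|D_1-D_1'|\le C4^{-n})\lesssim(3/8)^n.
\end{equation}
Now $p_I$ is the probability that the first $j+1$ digits of $D$ form a point of $Z(I)$.
On this event, $|D_2|\gtrsim1$ and $D_1\in-D_2I+[-4^{-n},4^{-n}]$.
For fixed $D_2$ with $|D_2|\gtrsim1$, these intervals have length $O(4^{-n})$ and bounded overlap.
Jensen's inequality in $D_2$ and \eqref{collide} give $\sum_Ip_I^2\lesssim(3/8)^n$.

For the other factor, we use
\begin{equation}\label{rhoL2}
\int_{|\xi|\le4^N}\bigl(\rho^2+|\rho'|^2\bigr)d\xi\lesssim4^N\,\PP(|D_1-D_1'|\le4^{-N})\lesssim(3/2)^N.
\end{equation}
To see this, insert the weight $\sinc^2(4^{-N}\xi/2)$ and expand the squares.
The Fourier transform of the weight is $O(4^N)$ and vanishes outside $[-4^{-N},4^{-N}]$.
The Sobolev inequality on each $I$ and Plancherel's theorem give
\begin{align*}
\sum_I\|g_I^*\|_2^2&\lesssim4^n\int_J\bigl(\|g_n\|_2^2+4^{-2n}\|\partial_tg_n\|_2^2\bigr)dt\\
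&\lesssim4^n\int W(4^{-n}\xi)^2\rho(\xi)^2\int_J\bigl(\rho^2+|\rho'|^2\bigr)(t\xi)\,dt\,d\xi.
\end{align*}
Split the $\xi$-integral into $|\xi|\le1$ and the ranges $4^{N-1}<|\xi|\le4^N$.
By \eqref{W} and \eqref{rhoL2}, the last expression is
$$\lesssim4^n\sum_{N=0}^n4^{4(N-n)}\,4^{-N}(3/2)^{2N}\lesssim(9/4)^n.$$
Since $\frac38\cdot\frac94=\frac{27}{32}$, \eqref{half} follows from \eqref{CS}.
\end{proof}

\subsection{From energy growth to small projections}

The idea is to discard squares as soon as they are stacked too high.
The surviving squares keep gaining energy, but their stacks are too low to hold much of it.

\begin{proof}[Proof of Proposition \ref{prune}]
For a square $Q$ of $\frac13K_k$, let $x_Q$ be the image under $\pi_t$ of its lower left corner, and let $\mu_Q$ be the image of $\mu|_Q$.
For two such squares,
\begin{equation}\label{pair}
\iint\Lambda_{k+m}(x-x')\,d\mu_Q(x)\,d\mu_{Q'}(x')=4^{-k}G_m\bigl(4^k(x_Q-x_{Q'})\bigr).
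\end{equation}
Put $\phi(Q)=\sum_{Q'}\Lambda(4^k(x_Q-x_{Q'}))$, where $Q'$ runs over generation $k$.
Then $\phi(Q)\simeq\Lambda_k*\mu_t(x)$ for all $x\in\pi_tQ$.
In particular, $\phi(Q)$ is at most a constant times the value of $\phi$ at the parent of $Q$.

Fix $1\le n\le N$ and $\lambda>0$, and call $Q$ {\bf heavy} if $\phi(Q)>\lambda$.
Let $\sigma_k$ be the sum of $\mu_Q$ over those squares $Q$ of generation $k$ that are not contained in any heavy square.
The measures $\sigma_k$ decrease with $k$; denote their masses by $|\sigma_k|$.
Write $\cE_i(\sigma)=\iint\Lambda_i(x-x')\,d\sigma(x)\,d\sigma(x')$.

Apply \eqref{pair} with $m$ and with $m+1$, and separate the terms with $Q=Q'$.
For $k\le n$ this gives
\begin{equation}\label{gain}
\cE_{k+m+1}(\sigma_k)-\cE_{k+m}(\sigma_k)\ge|\sigma_k|F_m-\sum_{j<k}\cD_{j,m}\ge\bigl(|\sigma_n|-\tfrac14\bigr)F_m.
\end{equation}
If $Q$ has generation $k\ge1$ and its parent is not heavy, then by \eqref{tails} the sum of \eqref{pair} over all $Q'$ is $O(4^{-k}\lambda E_m)$.
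Therefore
$$\cE_{k+m}(\sigma_{k-1})-\cE_{k+m}(\sigma_k)\lesssim\lambda E_m\bigl(|\sigma_{k-1}|-|\sigma_k|\bigr),\qquad\cE_{n+m}(\sigma_n)\lesssim\lambda E_m.$$
Summing \eqref{gain} over $0\le k<n$ and regrouping, we obtain
$$n\bigl(|\sigma_n|-\tfrac14\bigr)F_m\le\cE_{n+m}(\sigma_n)+\sum_{k=1}^n\bigl[\cE_{k+m}(\sigma_{k-1})-\cE_{k+m}(\sigma_k)\bigr]\lesssim\lambda E_m.$$
Let $R=E_m/F_m\gtrsim1$, and take $\lambda=cn/R$ with $c$ small.
Then $|\sigma_n|\le\frac12$.

On the projection of a heavy square, the Hardy--Littlewood maximal function of $\mu_t$ is $\gtrsim\lambda$.
So the union of these projections has measure $O(1/\lambda)$.
At most half of the squares of generation $n$ lie in no heavy square, and each of them meets $\frac13K_{n+k}$ in a copy of $\frac13K_k$ scaled by $4^{-n}$.
Thus
$$L_{n+k}\le CR/n+\tfrac12L_k\qquad(1\le n\le N,\ k\ge0).$$
Let $A=\max_{k\le N}kL_k$.
For $9\le k\le N$, use this inequality with $n=\lceil k/4\rceil\le k/3$ and with $k-n$ in place of $k$.
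It gives $kL_k\le4CR+\frac34A$.
Since $kL_k\le8$ for $k\le8$, we conclude that $A\lesssim R$.
\end{proof}

\subsection{Approximate tilings}\label{SecTiling}

We begin the proof of Proposition \ref{weak}.
We may assume that $\eps$ is smaller than any given absolute constant.
Let $m$ be the least integer with $\theta^m\le\eps^2$, so that $m\simeq\log(1/\eps)$ and $4^{-m}\le\eps^{10}$.
By \eqref{conv}, it suffices to prove that $|T|\lesssim\eps$, where
$$T=\Bigl\{t\in J:F\le\eps B,\ \sum_{n\ge m}|F_n-F|\le\eps\Bigr\}.$$
Write $E=E_m$ and $\delta=m\eps$.
For $t\in T$ we have $B\le E+\eps$, and therefore
\begin{equation}\label{slow}
F_n\lesssim\eps E\quad(n\ge m),\qquad E_{4m}-E\lesssim\delta E.
\end{equation}
The goal of this subsection is to show that the increments are usually small long before generation $m$.

\begin{prop}[Early saturation]\label{early}
There are an integer $k_0\simeq\log m$ and a set $T'\subset T$ with $|T\setminus T'|\lesssim\eps$ such that, for $t\in T'$,
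$$E\le m^5\qquad\text{and}\qquad F_n\lesssim m^{-15}\quad\text{for all }n\ge k_0.$$
\end{prop}

We use the smoothed density $h=\psi_{4m}*\mu_t$ and two signed versions of it that record a single digit:
$$a_k(x)=\EE\,(-1)^{\alpha_k}\psi_{4m}(x-\pi_tX),\qquad b_k(x)=\EE\,(-1)^{\beta_k}\psi_{4m}(x-\pi_tX).$$
Clearly $|a_k|,|b_k|\le h$.
We have
\begin{equation}\label{prod}
|\wh h(\xi)|^2=\wh\Lambda(4^{-4m}\xi)\prod_{i\ge1}\cos^2(\pi4^{-i}\xi)\prod_{i\ge1}\cos^2(\pi4^{-i}t\xi).
\end{equation}
To obtain $|\wh a_k|^2$ or $|\wh b_k|^2$, replace the $k$th cosine by a sine in the first or second product, respectively.

Let $l=3m$.
Given a parameter $1\le A\le m^{20}$, put
$$M=\Bigl\lfloor\frac1{Am\delta}\Bigr\rfloor,\qquad r=\Bigl\lfloor\log_4\frac{M}{Am}\Bigr\rfloor.$$
Then $4^{-r}\simeq A^2m^3\eps$ and $m\lesssim r\le m$.
Given also an integer $0\le s\le r/20$, define the {\bf resonant sets}
\begin{align*}
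\cR_*&=\bigl\{\xi:\|4^{-l}t\xi-\tfrac12\|\le4^{-r},\ \|4^{s-l}\xi\|\le4^{s-r}\bigr\},\\
\cR_k&=\bigl\{\xi:\|4^{-l}t\xi\|\le4^{-r},\ \|4^{-k}\xi-\tfrac12\|\le4^{-r}\bigr\},\qquad l-r+2\le k\le l-s.
\end{align*}
Sums over $k$ below are over this range, which has at most $m$ elements.

On each resonant set we have $|\xi|\ge4^l/3$.
This is clear for $\cR_*$.
On $\cR_k$, the second condition gives $|\xi|\ge4^k/3$, so $4^{-l}|t\xi|>4^{-r}$, and the first condition then forces $4^{-l}|t\xi|\ge\frac12$.

\begin{lem}[Concentration on the resonant sets]\label{tile}
For $t\in T$, we have $E_{4m}-\|b_l\|_2^2\lesssim\delta E$ and
$$\int_{\R\setminus\cR_*}|\wh b_l|^2\lesssim\frac EA+\sum_k\int_{\cR_k}|\wh a_k|^2.$$
\end{lem}

\begin{proof}
{\em Step 1: $h$ is nearly invariant, and the digits are nearly determined.}
Write $|\wh h|^2=\wh G_m+(\wh G_{4m}-\wh G_m)$, a sum of nonnegative functions.
For $|u|\le2M4^{-2m}$, \eqref{slow} gives
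\begin{equation}\label{inv}
\|h(\cdot+u)-h\|_2^2\le(4^mu)^2E+4(E_{4m}-E)\lesssim\delta E.
\end{equation}
Let $2m\le k\le3m$.
By \eqref{cond},
\begin{equation}\label{det}
\bigl\|h-|b_k|\bigr\|_2^2\le\int(h^2-b_k^2)=2\,\EE\bigl[\Lambda_{4m}(\pi_tD);\beta_k\ne\beta_k'\bigr]\le2(E_{4m}-E_{4m-k})\lesssim\delta E.
\end{equation}
This proves the first assertion.
The same bound holds for $a_k$.

{\em Step 2: the signs alternate over long distances.}
Let $\tau=t4^{-k}$.
Changing $\beta_k$ from $0$ to $1$ moves $\pi_tX$ by $\tau$, which gives the identity
\begin{equation}\label{flip}
b_k(x+\tau)+b_k(x)=h(x+\tau)-h(x).
\end{equation}
We use a discrete form of the Modica--Mortola inequality \cite{MM}.
For real $y_0,\dots,y_j$ and $H\ge0$,
$$|y_j-y_0|^2\lesssim\sum_{i<j}|y_{i+1}-y_i|^2+\sum_{i\le j}(|y_i|-H)^2,$$
with a constant independent of $j$.
Indeed, put $\Delta_i=||y_i|-H|$.
If $y_0y_j\ge0$, then $|y_j-y_0|\le\Delta_0+\Delta_j$.
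Otherwise $y_iy_{i+1}\le0$ for some $i$, so $H\le|y_{i+1}-y_i|+\Delta_i$, while $|y_j-y_0|\le2H+\Delta_0+\Delta_j$.

Apply this with $y_i=(-1)^ib_k(x+i\tau)$ and $H=h(x)$, and integrate in $x$.
By \eqref{inv}, \eqref{det}, and \eqref{flip},
\begin{equation}\label{alt}
\|b_k(\cdot+jt4^{-k})-(-1)^jb_k\|_2^2\lesssim M\delta E\qquad(0\le j\le M).
\end{equation}
The same holds for $a_k$ with the shifts $j4^{-k}$.
The kernel $S(x)=M^{-1}\sum_{0\le j<M}e(jx)$ satisfies $|S(x)|\le\min(1,(2M\|x\|)^{-1})$.
Averaging \eqref{alt} over $j$ and using Plancherel's theorem, we get
\begin{equation}\label{spec}
\int_{\|4^{-k}t\xi-1/2\|\ge1/M}|\wh b_k|^2+\int_{\|4^{-k}\xi-1/2\|\ge1/M}|\wh a_k|^2\lesssim M\delta E.
\end{equation}

{\em Step 3: shifts in the other coordinate.}
Let $l-r+2\le k\le l-s$, $u=4^{-k}$, and $v=b_l(\cdot+u)-b_l$.
Split $h=h^0+h^1$ and $b_l=b^0+b^1$ according to the value of $\alpha_k$.
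Then $h^1(x+u)=h^0(x)$ and $b^1(x+u)=b^0(x)$, so
$$|v(x)|=|b^0(x+u)-b^1(x)|\le h^0(x+u)+h^1(x)=h(x+u)-a_k(x).$$
Replace $x$ by $x+jt4^{-l}$ and average over $0\le j<M$.
By \eqref{alt} for $b_l$ and \eqref{inv},
$$|v|\le h-\bar a+f_1,\qquad\text{where }\ \bar a=\frac1M\sum_{0\le j<M}a_k(\cdot+jt4^{-l})\ \text{ and }\ \|f_1\|_2^2\lesssim M\delta E.$$
Let $f_2=||b_l|-h|+||b_l(\cdot+u)|-h|$, so that $\|f_2\|_2^2\lesssim\delta E$.
Where $b_l(x)b_l(x+u)\ge0$, we have $|v|\le f_2$.
Elsewhere, $2h\le|v|+f_2$.
In both cases $|v|\le2|\bar a|+2|f_1|+f_2$.
Using \eqref{spec} for $a_k$, we conclude that
\begin{align*}
\int_{\|4^{-k}\xi\|>1/16}|\wh b_l|^2\lesssim\|v\|_2^2&\lesssim\int|S(4^{-l}t\xi)|^2|\wh a_k(\xi)|^2d\xi+M\delta E\\
&\lesssim\int_{\cR_k}|\wh a_k|^2+\Bigl(\frac{4^r}M\Bigr)^2E+M\delta E\lesssim\int_{\cR_k}|\wh a_k|^2+\frac E{Am}.
\end{align*}

Finally, $\|4x\|=4\|x\|$ whenever $\|x\|\le\frac1{16}$.
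So if $\|4^{-k}\xi\|\le\frac1{16}$ for all $k$ in our range, then $\|4^{s-l}\xi\|\le4^{s-r}$.
Summing the last display over $k$ and adding \eqref{spec} for $b_l$ proves the lemma.
\end{proof}

We next bound the mass of the resonant sets, first on average and then for individual $t$.
Let $\cR_*^+=\cR_*\cap\{|\xi|\ge4^{l+20s}\}$, and put
$$\Theta(\xi)=\prod_{i=l-s+1}^{l}\cos^2(\pi4^{-i}\xi),\qquad\Theta_*(\xi)=\prod_{i=l+1}^{l+3s}\cos^2(\pi4^{-i}\xi).$$

\begin{lem}[Average mass of the resonant sets]\label{avg}
For every interval $I\subset J$ of length at most $4^{-20s}$,
\begin{align*}
\int_J\int_{\cR_k}\Theta\,|\wh a_k|^2\,d\xi\,dt&\lesssim m4^{-r}(3/4)^s,&
\int_J\int_{\cR_*}|\wh b_l|^2\,d\xi\,dt&\lesssim m4^{-r}2^s,\\
\int_J\int_{\cR_*^+}\Theta_*|\wh b_l|^2\,d\xi\,dt&\lesssim m4^{-r}(27/32)^s,&
\int_I\int_{\cR_*^+}|\wh b_l|^2\,d\xi\,dt&\lesssim m4^{-r}2^{-19s}.
\end{align*}
\end{lem}

\begin{proof}
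For a $1$-periodic function $\phi\ge0$, let $[\phi]=\sup_x\sum_{j=0}^3\phi(x+j/4)$.
On any interval of length $4^N$,
\begin{equation}\label{transfer}
\int\prod_{i=1}^N\phi_i(4^{-i}\xi)\,d\xi\le\prod_{i=1}^N[\phi_i].
\end{equation}
This follows by induction, on cutting the interval into four equal parts.
The value of $[\phi]$ is $2$ for $\cos^2\pi x$ and $\sin^2\pi x$, it is $\frac32$ for $\cos^4\pi x$, and it is $1$ for the indicator of an arc of length $\frac18$.

Restrict to $4^{N-1}<|\xi|\le4^N$.
Only $l\le N\le4m$ occurs.
Substitute $\zeta=t\xi$, so that $dt\simeq4^{-N}d\zeta$ and $|\zeta|\le4^N$.
Keep only the first $N$ factors of each product in the formula for $|\wh a_k|^2$ or $|\wh b_l|^2$.
With no constraints or weights, \eqref{transfer} would give the bound $O(4^{-N}\cdot2^N\cdot2^N)=O(1)$.

A constraint $\|4^{-k}\xi-\omega\|\le4^{-r}$ confines $4^{-i}\xi$ modulo $1$ to a fixed arc of length $\frac18$ for each of the $r-1$ indices $k-r+2\le i\le k$.
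Replacing the corresponding factors by indicators of these arcs gains $2^{1-r}$.
The same applies to $\zeta$.
So the two constraints together gain $O(4^{-r})$ for $\cR_k$ and $O(2^s4^{-r})$ for $\cR_*$.

Each factor of $\Theta$ or $\Theta_*$ turns an unconstrained $\cos^2$ into $\cos^4$, and gains $\frac34$.
Here we use that $N\ge l+20s$ on $\cR_*^+$, and we note that $2(\frac34)^3=\frac{27}{32}$.
Finally, if $t\in I$, then for fixed $\xi$ the variable $\zeta$ lies in an interval of length $4^{N-20s}$.
Integrate in $\zeta$ first, keeping only the first $N-20s\ge l$ factors.
This gains a further $2^{-20s}$.
Summing over $N$ gives all four bounds.
\end{proof}

Let $U$ be the set of $t\in J$ that lie within $4^{-20s}$ of a rational with denominator at most $2\cdot4^{4s}$.
It is covered by $O(4^{8s})$ intervals of length $4^{-20s}$.

\begin{lem}[Sparseness of the resonant sets]\label{sparse}
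Let $t\in T$, $\lambda>0$, and $s\le r/40$.
Then
$$\int_{\cR_k\cap\{\Theta\le\lambda\}}|\wh a_k|^2\lesssim\lambda E^2,\qquad\text{and, if }t\notin U,\qquad\int_{\cR_*\cap\{\Theta_*\le\lambda\}}|\wh b_l|^2\lesssim\lambda E^2.$$
\end{lem}

\begin{proof}
Call a set $(n_1,n_2)$-sparse if its intersection with any interval of length $4^{n_2}$ can be covered by $O(1)$ intervals of length $4^{n_1}$.
Applying its two constraints in turn, and using $l-r\le k$, we see that $\cR_k$ is $(k-r,l)$-sparse.

If $t\notin U$, then $\cR_*$ is $(l-r,l+3s)$-sparse.
To check this, take $\xi,\xi'\in\cR_*$ such that $x=4^{-l}(\xi-\xi')$ satisfies $|x|\le4^{3s}$.
There are integers $p,q$ with $|tx-p|\le2\cdot4^{-r}$ and $|x-4^{-s}q|\le2\cdot4^{-r}$.
If $p\ne0$, then $|x|\ge\frac12$, $0<|q|\le2\cdot4^{4s}$, and $|t-4^sp/q|\lesssim4^{-r}$, which puts $t$ in $U$.
So $p=0$ and $|\xi-\xi'|\lesssim4^{l-r}$.

In both cases, the sine factor and all the factors of $\Theta$ or $\Theta_*$ have indices in $(n_1,n_2]$.
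By \eqref{prod}, the integrand is therefore at most $\lambda\,\Pi(\xi)\,|\wh f(4^{-n_2}\xi)|^2$, where
$$\Pi(\xi)=\EE\,e(\xi\pi_t\widetilde D),\qquad\widetilde D=\sum_{i\le n_1}d_i4^{-i},\qquad f=\psi_{4m-n_2}*\mu_t.$$
For every $\xi_0$,
$$\int\wh\Lambda(4^{-n_1}(\xi-\xi_0))\,\Pi(\xi)\,d\xi\le\EE\,\Lambda_{n_1}(\pi_t\widetilde D)\simeq E_{n_1}\lesssim E.$$
Since $\Pi\ge0$, its integral over any interval of length $4^{n_1}$ is $O(E)$.
By the Sobolev inequality and the bound $f(x)\lesssim x^{-4}$ for $|x|\ge2$,
$$\sum_{j\in\Z}\sup_{[j,j+1]}|\wh f|^2\lesssim\int(1+x^2)f(x)^2dx\lesssim E_{4m-n_2}\lesssim E.$$
By sparseness, the integrals in the lemma are at most a constant times $\lambda$ times the product of these two bounds.
\end{proof}

\begin{rem}\label{swap}
Lemmas \ref{tile}--\ref{sparse} hold with the same proofs if we exchange $a$ with $b$, and $\xi$ with $t\xi$ in the definitions of $\cR_*$, $\cR_k$, $\Theta$, and $\Theta_*$.
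The new sets still lie in $\{|\xi|\ge4^l/3\}$, and the rational in the last proof becomes $q/(4^sp)$ with $|p|\le2\cdot4^{3s}$.
\end{rem}

\begin{proof}[Proof of Proposition \ref{early}]
First take $s=0$, so that $\Theta=1$, and let $A$ be a large absolute constant.
For $t\in T$ we have $\|b_l\|_2^2\ge E/2$, so Lemma \ref{tile} gives
$$E\lesssim\int_{\cR_*}|\wh b_l|^2+\sum_k\int_{\cR_k}|\wh a_k|^2.$$
By Lemma \ref{avg}, $\int_TE\,dt\lesssim m^24^{-r}\lesssim m^5\eps$.
After removing a set of measure $O(\eps)$ from $T$, we have $E\le m^5$.

Now take $A=m^{20}$, so that $4^{-r}\simeq m^{43}\eps$.
Let $s\simeq\log m$ be the least integer with $(27/32)^s\le m^{-100}$, and set
$$Y(t)=\sum_k\int_{\cR_k}\Theta\,|\wh a_k|^2+\int_{\cR_*^+}\bigl(\Theta_*+\one_U(t)\bigr)|\wh b_l|^2.$$
Lemma \ref{avg} gives
$$\int_JY\,dt\lesssim m^24^{-r}\bigl((27/32)^s+4^{8s}2^{-19s}\bigr)\lesssim m^{-55}\eps.$$
After removing another set of measure $O(\eps)$, we have $Y\le m^{-55}$.
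Lemmas \ref{tile} and \ref{sparse}, with $\lambda=m^{-26}$, then show that
\begin{equation}\label{tail}
\int_{|\xi|\ge4^{l+20s}}|\wh b_l|^2\lesssim\frac EA+m\lambda E^2+\frac Y\lambda\lesssim m^{-15}.
\end{equation}
By Remark \ref{swap}, the same holds for $a_l$ after one more such removal.
Let $T'$ be the set that remains, and let $k_0=21s$.

Let $t\in T'$.
For $n\ge m$, the bound on $F_n$ follows from \eqref{slow}, so suppose that $k_0\le n\le m$.
By \eqref{cond},
$$F_n=\EE\bigl[\Lambda_{l+n}(\pi_tD);\ d_1=\dots=d_{l-1}=0,\ d_l\ne0\bigr].$$
On this event, $\alpha_l\ne\alpha_l'$ or $\beta_l\ne\beta_l'$.
Since $|\wh b_l(\xi)|\le|\EE\,(-1)^{\beta_l}e(\xi\pi_tX)|$,
\begin{align*}
2\,\EE\bigl[\Lambda_{l+n}(\pi_tD);\beta_l\ne\beta_l'\bigr]&=E_{l+n}-\int\wh\Lambda(4^{-l-n}\xi)\,\bigl|\EE\,(-1)^{\beta_l}e(\xi\pi_tX)\bigr|^2d\xi\\
&\le E_{4m}-\|b_l\|_2^2+\int\bigl(1-\wh\Lambda(4^{-l-n}\xi)\bigr)|\wh b_l(\xi)|^2d\xi\\
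&\lesssim\delta E+16^{-s}E+m^{-15}\lesssim m^{-15}.
\end{align*}
In the last line we used \eqref{tail} and $1-\wh\Lambda(x)\lesssim\min(1,x^2)$.
The event $\alpha_l\ne\alpha_l'$ is handled in the same way.
\end{proof}

\subsection{Rational directions}\label{SecRational}

It remains to show that every $t\in T'$ is very close to a rational with small denominator.
We need to know that $F_n$ cannot decay too quickly.
The construction below is a weighted form of Newhouse's argument for intersecting thick Cantor sets \cite{New}.

\begin{lem}[Pointwise bounds on the increments]\label{point}
Let $t=\frac12+\eta\in J$.
For all $j,n\ge0$,
\begin{gather}
F_n\gtrsim\max\bigl(4^{-n},\ \eta^{1/4}4^{-3n/4}\bigr),\label{low}\\
F_{j+n}\lesssim F_jE_n,\qquad|F_{j+n+1}-F_{j+n}|\lesssim F_jF_n.\label{submult}
\end{gather}
If $\eta>0$, then there are $\nu\ge0$ with $4^\nu\eta\simeq1$ and $z\in Z_\nu$ with $|\pi_tz|\le3t/5$.
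\end{lem}

\begin{proof}
We construct $z^{(n)}\in Z_n$, starting from $z^{(0)}=(1,-1)$ and appending one digit at a time.
Let $u_n=\pi_tz^{(n)}$.
As long as $u_n>3t/5$, append $(-1,-1)$, so that $u_{n+1}=4u_n-1-t\ge-3t/5$.
During this stage, $\frac{1+t}3-u_n=4^{n+1}\eta/3$.
Since $\frac{1+t}3-\frac{3t}5\in[\frac1{15},\frac15]$, the stage ends at an index $\nu$ with $4^\nu\eta\simeq1$ and $|u_\nu|\le3t/5$.
If $\eta=0$, it never ends.

From then on we keep $|u_n|\le3t/5$.
By symmetry, suppose that $u_n\ge0$.
If $4u_n\le1+3t/5$, then one of $4u_n$, $4u_n-t$, $4u_n-1$ has modulus at most $3t/5$.
We append the corresponding digit, which multiplies the weight by at least $\frac12$.
Otherwise we append $(-1,-1)$, which multiplies the weight by $\frac14$.
In that case $|u_{n+1}|\le2t/5$, so $4|u_{n+1}|\le1+3t/5$, and the next step is of the first kind.

Thus $|u_n|\le1$ and $w(z^{(n)})\ge4^{-n-1}$ for all $n$, while $w(z^{(n)})\gtrsim4^{-\nu}8^{-(n-\nu)/2}$ for $n\ge\nu$.
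By \eqref{Frec}, $F_n\gtrsim w(z^{(n)})$, and \eqref{low} follows.
From \eqref{low}, \eqref{tails}, and $|g_n|\le F_n$, we get $|g_n|\lesssim F_n\Lambda$.
Inserting this bound and $G_n\lesssim E_n\Lambda$ into \eqref{Ddef} and \eqref{Frec} gives \eqref{submult}.
\end{proof}

\begin{lem}[Directions away from $\frac12$]\label{away}
Let $t\in T'$ with $t\ge\frac12+m^{-2}$.
Then $\|qt\|<\eps^{11/10}$ for some integer $1\le q\le\eps^{-1/50}$.
\end{lem}

\begin{proof}
By Dirichlet's theorem, there are coprime integers $1\le p\le q\le\eps^{-1/50}$ such that $\gamma=qt-p$ satisfies $|\gamma|\le\eps^{1/50}$.
Suppose for contradiction that $|\gamma|\ge\eps^{11/10}$.
Define $j$ by $4^{-j-1}<|\gamma|\le4^{-j}$, so that $m\lesssim j<m$.
Put
$$i=j-k_0,\qquad P=16^{k_0}+1\le m^C.$$
We will show that $F_i$ is smaller than \eqref{low} allows.

{\em Step 1: twisted increments are small.}
Let
$$H_n(\zeta)=\EE\,\Lambda_n(\pi_tD)e(\zeta D_2)=\int\wh\Lambda(4^{-n}\xi)\rho(\xi)\rho(t\xi+\zeta)\,d\xi,$$
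so that $0\le H_n\le E_n$.
Fix an odd integer $k$ with $|k|\le P$.
Put $\zeta=4^mk\gamma$, and write $y=tx+k\gamma$.
By \eqref{W},
\begin{equation}\label{twist}
0\le H_{m+1}(\zeta)-H_m(\zeta)\lesssim4^m\int_{|x|\le1/25}x^2\rho(4^mx)\rho(4^my)\,dx.
\end{equation}
We compare the integrand with $\rho(\xi)\rho(t\xi)$ at $\xi=4^m(kq+x)$, where $t\xi=4^m(kp+y)$.

For an integer $n$, periodicity of the first $m$ factors gives $\rho(4^m(n+x))\ge\rho(4^mx)\rho(n+x)$.
Moreover, $\rho(u)\ge\rho(u)\rho(u/2)=\sinc^2(u/2)$.
So for $|x|\le\frac1{10}$, we have $\rho(n+x)\gtrsim n^{-2}$ if $n$ is odd, and $\rho(n+x)\gtrsim x^2n^{-2}$ for every $n\ne0$.
At least one of $kq$ and $kp$ is odd, and hence
$$\min(x^2,y^2)\,\rho(4^mx)\rho(4^my)\lesssim(Pq)^4\rho(\xi)\rho(t\xi).$$
At these frequencies, $\wh\Lambda(4^{-m}\xi)=0$ and $\wh\Lambda(4^{-2m}\xi)\ge\frac12$.
Also $x^2\lesssim\min(x^2,y^2)+P^2\gamma^2$.
Therefore \eqref{twist} is at most a constant times $(Pq)^4(E_{2m}-E_m)+P^2\gamma^2H_{m+2}(\zeta)$.
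By \eqref{slow} and $E\le m^5$,
\begin{equation}\label{twist2}
H_{m+1}(\zeta)-H_m(\zeta)\lesssim\Delta:=(Pq)^4m^6\eps+P^2m^5\gamma^2.
\end{equation}

{\em Step 2: isolating generation $i$.}
Since $P$ is odd, $\Phi(x)=\cos^P(2\pi x)$ is a convex combination of the functions $e(kx)$ with $k$ odd and $|k|\le P$.
Let $V=4^m\gamma D_2$.
Then \eqref{twist2} gives $\EE\,(\Lambda_{m+1}-\Lambda_m)(\pi_tD)\Phi(V)\lesssim\Delta$.
Separating the event $d_1=0$, rescaling, and using \eqref{cond}, we also have
$$\EE\,\Lambda_{m+1}(\pi_tD)\Phi(V)=\EE\,\Lambda_m(\pi_tD)\Phi(V/4)+O(F_m).$$
Since $F_m\lesssim m^5\eps\le\Delta$, it follows that
\begin{equation}\label{flux}
\EE\,\Lambda_m(\pi_tD)\bigl[\Phi(V/4)-\Phi(V)\bigr]\le C\Delta.
\end{equation}

For $0\le n<m$, let $\Omega_n$ be the event that the first nonzero digit of $D$ is $d_{m-n}$.
By \eqref{cond}, $\EE[\Lambda_m(\pi_tD);\Omega_n]=F_n$.
On $\Omega_n$ we have $\frac234^{n-m}\le|D|_\infty\le\frac434^{n-m}$.
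The bracket in \eqref{flux} is always at least $-2$.
Outside $\Omega_j\cup\dots\cup\Omega_{m-1}$ it is nonnegative, because there $|V|\le\frac13$, and $\Phi$ is even and decreases on $[0,\frac12]$.

On the part of $\Omega_i$ where $|\pi_tD|\le\frac134^{i-m}$, we have $|D_2|\ge\frac134^{i-m}$.
There $|V|\simeq4^{-k_0}\simeq P^{-1/2}$, so the bracket is $\gtrsim1$.
The rest of $\Omega_i$ has probability $O(4^{i-m})$, and on it $\Lambda_m(\pi_tD)\lesssim4^{m-4i}$.
It therefore contributes $O(4^{-3i})$ to $F_i$, which is less than $F_i/2$ by \eqref{low}.
Thus \eqref{flux} implies
\begin{equation}\label{Fi}
F_i\lesssim\Delta+\sum_{n=j}^{m-1}F_n.
\end{equation}

{\em Step 3: absorbing the errors.}
For $n\ge j$ we have $n-i\ge k_0$.
So \eqref{submult} and Proposition \ref{early} give $|F_{n+1}-F_n|\lesssim F_iF_{n-i}\lesssim m^{-15}F_i$.
Summing back from generation $m$, we obtain
$$\sum_{n=j}^{m-1}F_n\lesssim mF_m+m^{-13}F_i\lesssim\Delta+m^{-13}F_i.$$
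By \eqref{low}, $F_i\gtrsim|\gamma|$, so $P^2m^5\gamma^2\lesssim m^C\eps^{1/50}F_i$.
For small $\eps$, both multiples of $F_i$ can be absorbed into the left side of \eqref{Fi}.
This leaves
$$F_i\lesssim(Pq)^4m^6\eps\lesssim\eps^{9/10}.$$
But \eqref{low} also gives $F_i\gtrsim m^{-1/2}|\gamma|^{3/4}\ge m^{-1/2}\eps^{33/40}$.
Since $\frac{33}{40}<\frac9{10}$, this is a contradiction for small $\eps$.
\end{proof}

\begin{lem}[Directions near $\frac12$]\label{near}
If $t=\frac12+\eta\in T$ and $\eta\le m^{-2}$, then $\eta\lesssim\eps$.
\end{lem}

\begin{proof}
We may assume that $\eta\ge\eps$.
Take $\nu$ and $z$ from Lemma \ref{point}; then $\nu\le m/2$ and $|\pi_tz|\le\frac13$.
Since $\pi_{1/2}X=\frac12\sum_k(2\alpha_k+\beta_k)4^{-k}$ is uniform on $[0,\frac12]$, \eqref{W} gives $F_n(\frac12)\lesssim4^{-n}$.
For $n\le\nu$, the maps $\pi_t$ and $\pi_{1/2}$ differ by $O(1)$ on $Z_n$, so $F_n(t)\simeq F_n(\frac12)$ by \eqref{Frec}.
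For $\nu\le n\le m$, \eqref{submult} gives $F_n\lesssim F_\nu E\lesssim\eta E$.
Summing, we get $E\lesssim1+m\eta E$, and so $E\lesssim1$.
It follows that
$$\sup_u|G_n(u)-G_k(u)|\le E_n-E_k\lesssim4^{-k}+m^{-1}\qquad(k\le n\le m).$$

At $t=\frac12$, the functions $G_k$ converge uniformly to $2(1-2|u|)_+$, which is at least $\frac23$ for $|u|\le\frac13$.
Fix a large absolute constant $k$.
The function $G_k(u)$ is continuous in $t$, uniformly in $u$.
Hence, for small $\eps$, we have $G_{m-\nu}\ge\frac12$ on $[-\frac13,\frac13]$ at the given $t$.
By \eqref{slow} and \eqref{Frec},
\[\eps\gtrsim F_m\ge w(z)G_{m-\nu}(\pi_tz)\gtrsim4^{-\nu}\simeq\eta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
For each $q\ge1$, the set $\{t\in J:\|qt\|<\eps^{11/10}\}$ has measure $O(\eps^{11/10})$.
By Lemmas \ref{away} and \ref{near}, $|T'|\lesssim\eps^{-1/50}\eps^{11/10}+\eps\lesssim\eps$.
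Proposition \ref{early} then gives $|T|\lesssim\eps$, as required.
\end{proof}

\section{The lower bound}\label{LBS}

In this section we prove Theorem \ref{lowerBd}.
As in \cite{BaV}, the logarithm comes from the directions near the one in which the projected squares tile an interval.
For lines, different ranges of directions can be treated separately.
A single translate of a curve has many tangent directions, so we combine the ranges in one weighted counting function.

Write $\pi=\pi_{1/2}$.
After applying a symmetry of the square, we may assume that $\cC$ contains an arc $\Gamma:[0,s_0]\to\R^2$, parametrized by arclength, with $\Gamma'$ bi-Lipschitz and $\pi\Gamma'(0)=0$.
We take $s_0$ small, and we may assume that $n$ is large.
Let $\omega=4^n\one_{K_n}$, which has integral $1$, and define
$$f(z)=\int_{1/n}^{s_0}\omega(z+\Gamma(s))\,\frac{ds}s.$$
This function vanishes outside $K_n-\cC$, and $\int f=\log(ns_0)$.
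By Cauchy--Schwarz, $\FavC(K_n)\gtrsim(\log n)^2/\int f^2$.
So Theorem \ref{lowerBd} is a consequence of the following estimate.

\begin{prop}[$L^2$ bound for the weighted counting function]\label{L2}
We have $\int_{\R^2}f^2\lesssim n\log n$.
\end{prop}

Let $\chi(v)=\int\omega(z)\omega(z+v)\,dz$, and note that $\chi\le4^n$.

\begin{lem}[Pair counting near the tiling direction]\label{count}
Fix $C\ge1$.
For $4^{-n}\le\tau\le\ell\le1$, let $V=\{v:|v|\ge\ell/C,\ |\pi v|\le C\tau\}$.
Then $\int_V\chi\lesssim\tau^2/\ell$.
If $\tau=4^{-n}$, then also $\chi\lesssim1/\ell$ on $V$.
The constants depend on $C$.
\end{lem}

\begin{proof}
For every $k$, the images under $\pi$ of the squares of $K_k$ tile $[0,\frac32]$.
Choose $k\le n$ with $4^{-k}\le\tau<4^{1-k}$.
We claim that there are $O(1/\ell)$ pairs of squares $Q,Q'$ of $K_k$ such that $Q'-Q$ meets $V$.
Each $Q$ belongs to $O(1)$ such pairs, by the tiling property.

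Let $i$ be least with $\sqrt2\,4^{-i}<\ell/C$, so that $4^i\simeq1/\ell$.
If $k\le i$, there are only $O(1/\ell)$ squares in all.
If $k>i$, then $Q$ and $Q'$ lie in different squares of $K_i$.
So $\pi Q$ is within $O(\tau)$ of an endpoint of one of the $4^i$ intervals of generation $i$, which leaves $O(4^i)$ choices for $Q$.
This proves the claim.

Each pair contributes at most $4^{-2k}$ to $\int_V\chi$.
When $k=n$, each pair contributes at most $1$ to $\chi(v)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
We have
\begin{equation}\label{f2}
\int f^2=2\iint_{1/n\le s'<s\le s_0}\chi\bigl(\Gamma(s)-\Gamma(s')\bigr)\,\frac{ds\,ds'}{ss'}.
\end{equation}
The arc is the graph of a strictly convex or concave function, so $(s,s')\mapsto v=\Gamma(s)-\Gamma(s')$ is injective on $\{s'<s\}$.
Its Jacobian has modulus $\simeq s-s'$.
Moreover, $|v|\simeq s-s'$ and $|\pi v|\lesssim s(s-s')$.

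For dyadic $\ell\le\sigma$ with $1/n\le\sigma\le1$, let $I(\sigma,\ell)$ be the integral of $\chi(v)\,ds\,ds'$ over the part of the domain where $\sigma/2<s\le\sigma$ and $\ell/2<s-s'\le\ell$.
There are three cases.
\begin{itemize}
\item If $\sigma\ell\ge4^{-n}$, we change variables and use Lemma \ref{count} with $\tau=\sigma\ell$.
This gives $I(\sigma,\ell)\lesssim\sigma^2$.
There are $O(n)$ such $\ell$.
\item If $4^{-n}\le\ell<4^{-n}/\sigma$, the pointwise bound in Lemma \ref{count} gives $I(\sigma,\ell)\lesssim\sigma$.
There are $O(\log n)$ such $\ell$.
\item If $\ell<4^{-n}$, then $I(\sigma,\ell)\le4^n\sigma\ell$.
These terms sum to $O(\sigma)$.
\end{itemize}
The region $s'\ge s/2$ therefore contributes to \eqref{f2} at most a constant times
$$\sum_\sigma\sigma^{-2}\bigl(n\sigma^2+\sigma\log n\bigr)\lesssim n\log n.$$
In the region $s'<s/2$, we have $\ell\simeq\sigma$, so the first case applies.
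There $1/(ss')\le2n/\sigma$, and the contribution is $\lesssim\sum_\sigma n\sigma\lesssim n$.
This proves the proposition, and with it Theorem \ref{lowerBd}.
\end{proof}

\end{document}
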